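\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bo}{\mathfrak{b}}
\newcommand{\nil}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\lev}{\mathfrak{l}}
\newcommand{\un}{\mathfrak{u}}
\newcommand{\orb}{\mathbb{O}}
\newcommand{\cov}{\widetilde{\mathbb{O}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
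\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}

\title[Sub-bundles and Covers of Nilpotent Orbits]{Sub-bundles of the Cotangent Bundle and Covers of Nilpotent Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Fix a connected complex reductive group $G$ and subgroups $T\subset B$, where $T$ is a maximal torus and $B$ is a Borel subgroup. The roots of $B$ are taken to be positive. We write $\g$ and $\bo$ for the Lie algebras of $G$ and $B$, and $\nil$ for the nilradical of $\bo$. By an \emph{ideal} we mean a $B$-stable subspace of $\nil$. An ideal $I$ determines a sub-bundle $Y_I=G\times_B I$ of the cotangent bundle of $G/B$, and
\[
H^i(Y_I,\cO)=\bigoplus_{j\ge0}H^i(G/B,S^j(I^*)).
\]
Following Achar and Sommers \cite{AS}, we call two ideals \emph{$G/B$-equivalent} when the $G$-modules $H^i(G/B,S^j(I^*))$ attached to them agree for every $i$ and $j$.

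The main theorem of \cite{AS} concerns certain ideals for $GL(n)$, indexed by the local systems on a nilpotent orbit. It says that these ideals are $G/B$-equivalent, that their higher cohomology is zero, and that $H^0$ is the ring of functions on the dual orbit. Fenn and Sommers \cite{FS} extended this to all ideals in type $A$ and conjectured the vanishing in every type. Outside type $A$, it was known for nilradicals of parabolic subalgebras, for the ideals $\g_{\ge2}$ coming from $\mathfrak{sl}_2$-triples \cite{Hi,Pa1}, and, by computation, for most ideals in the exceptional groups (see \cite[\S5.1]{FS}). The proofs in \cite{AS} and \cite{FS} pass from one ideal to another, one root at a time.

In this paper, we settle the problem for all $G$ and all $I$ (Theorem~\ref{main}). The higher cohomology always vanishes, and it does so even for an arbitrary $B$-stable subspace of $\g$. For an ideal, $H^0$ is the ring of functions on a finite cover of a nilpotent orbit, and this cover is a complete invariant for $G/B$-equivalence. The proof uses Hodge theory in place of moves between ideals.

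One can ask for more. Let $\cL_\lambda$ denote the line bundle $G\times_B\C_{-\lambda}$ on $G/B$, and also its pull-back to $Y_I$.

\begin{conj}\label{conj}
If $\lambda$ is dominant, then $H^i(Y_I,\cL_\lambda)=0$ for every ideal $I$ and every $i>0$.
\end{conj}

Broer proved this for $I=\nil$ \cite{Br1}. When $I$ is the nilradical of a parabolic subalgebra $\p$, he proved it for characters $\lambda$ of $\p$ and asked about general $\lambda$ \cite{Br2}. For $GL(n)$ the statement is a conjecture of Chen and Haiman, now a theorem of Kato \cite{Ka}; see also Hague \cite{Ha} and Grantcharov \cite{Gr}. In all types, Panyushev \cite{Pa2} proved vanishing when $\lambda+\rho-\sum_{\g_\alpha\subset I}\alpha$ is dominant, a condition which in general keeps $\lambda$ far from many walls.

We do not prove Conjecture~\ref{conj} in full. For the symplectic and orthogonal groups, we prove it for every $I$ and all dominant $\lambda$ outside at most one, respectively two, hyperplanes (Theorem~\ref{classical}). For symplectic groups this includes all regular dominant weights, and it includes all dominant weights if $I$ contains the long simple root.

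The paper is arranged as follows. In section 2, we attach a cover of a nilpotent orbit to an ideal and study the general fiber of $Y_I\to\g$. In section 3, we prove the main theorem. Section 4 is devoted to Conjecture~\ref{conj}.

\section{The cover attached to an ideal}

For a nilpotent element $e$, let $A(e)$ be the component group of its centralizer in the \emph{adjoint} group of $G$. When $\g$ is simple, $A(e)$ is $S_3$, $S_4$, $S_5$, or an elementary abelian $2$-group \cite{CM}. In particular, for any $G$, every representation of $A(e)$ is self-dual.

Let $I$ be an ideal. The map $\mu:Y_I\to\g$, $(g,x)\mapsto g\cdot x$, is projective, and its image is the closure of a nilpotent orbit $\orb_I$. Choose $e\in\orb_I$, with centralizer $G^e$, and put $F=\mu^{-1}(e)$. Since
\[
\mu^{-1}(\orb_I)\simeq G\times_{G^e}F
\]
is open in $Y_I$, it is smooth and irreducible. Hence $F$ is smooth and projective, and $A(e)$ permutes its connected components transitively.

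\begin{defn}
Let $K_I\subset A(e)$ be the stabilizer of a component of $F$; it is well-defined up to conjugacy. Let $\cov_I\to\orb_I$ be the $G$-equivariant cover with fiber $A(e)/K_I$.
\end{defn}

Fibers of this kind were studied by De Concini, Lusztig, and Procesi \cite{DLP}. For equivalence classes of ideals in the exceptional groups, see Sommers \cite{So}.

Put $X_I=\Spec\C[Y_I]$, so that $Y_I\to X_I\to\overline{\orb}_I$ is the Stein factorization of $\mu$. The variety $X_I$ is normal, and the preimage of $\orb_I$ in it is $\cov_I$. Nilpotent orbits have even dimension, so the complement of $\cov_I$ has codimension at least two. Therefore
\begin{equation}\label{H0}
\C[Y_I]=\C[\cov_I].
\end{equation}
Scaling the fibers of $Y_I$ induces an action of $\C^\times$ on $\cov_I$ which lifts the scaling of $\orb_I$. Such a lift is unique, so the resulting grading $\C[\cov_I]=\bigoplus_j\C^j[\cov_I]$ depends only on the cover. Linear functions on $\g$ have degree one.

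\begin{exam}
In $Sp(4)$, the nilradicals of the two maximal parabolic subalgebras both have $\orb_I=\orb_{[2,2]}$, but the covers have degrees $1$ and $2$. The spaces $H^0(G/B,I^*)$ consist of the vector fields on a three-dimensional quadric and on $\mathbb P^3$, and have dimensions $10$ and $15$. So outside type $A$, the orbit alone does not determine the cohomology.
\end{exam}

The following fact is known \cite{Br3}; we recall the argument.

\begin{lem}\label{rational}
The variety $X_I$ has klt, hence rational, singularities. Its canonical sheaf has a $G$-invariant generator.
\end{lem}

\begin{proof}
By Hinich and Panyushev \cite{Hi,Pa1}, the normalization of $\overline{\orb}_I$ is Gorenstein with rational singularities. It is therefore canonical \cite[Corollary 5.24]{KM}. The map from $X_I$ to this normalization is finite and \'etale in codimension one, so $X_I$ is klt \cite[Proposition 5.20]{KM}, and klt singularities are rational \cite[Theorem 5.22]{KM}. The generator is the top power of the Kirillov--Kostant form.
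\end{proof}

The next proposition also follows from a result of Precup and Sommers \cite[\S3]{PS}, based on the case-by-case analysis in \cite{DLP}, that the homology of $F$ is spanned by algebraic cycles. We give a short direct proof. The device of passing to $F\times F$ is familiar from the use of the Steinberg variety in Springer theory.

\begin{prop}\label{fiber}
We have $H^i(F,\cO_F)=0$ for $i>0$.
\end{prop}

\begin{proof}
By Hodge symmetry, it suffices to show that $E=H^0(F,\Omega^i)$ is zero. Suppose that it is not. The group $G^e$ acts on $E\subset H^i(F,\C)$ through $A(e)$. As $E$ is self-dual, $E\otimes E$ has a nonzero invariant. So $H^{2i}(F\times F,\C)$ contains a nonzero $A(e)$-invariant class of type $(2i,0)$.

Consider the smooth variety
\[
Z=G\times_{G^e}(F\times F)=\{(x,gB,g'B)\mid x\in\orb_I\cap g\cdot I\cap g'\cdot I\},
\]
and let $\overline Z$ be a smooth projective compactification. The map $Z\to\orb_I$ is smooth and projective, and its monodromy on $H^{2i}(F\times F,\C)$ factors through $A(e)$. By Deligne's invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{De}, every monodromy-invariant class is restricted from $\overline Z$. Restriction is a morphism of Hodge structures, so $\overline Z$ carries a nonzero holomorphic $2i$-form.

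This is impossible, because every component $Z'$ of $Z$ is rational. Indeed, $Z'$ is $G$-stable, so its image in $G/B\times G/B$ contains a dense $G$-orbit, say the orbit $\Omega$ of $(B,wB)$. The part of $Z$ over $\Omega$ is an open subset of the vector bundle on $\Omega$ with fiber $I\cap w\cdot I$. The part of $Z'$ over $\Omega$ is a nonempty open subset both of this bundle and of $Z'$. Since $\Omega$ is rational, so is $Z'$.
\end{proof}

\section{Cohomology of the sub-bundles}

We can now state the main result.

\begin{thm}\label{main}
Let $G$ be a connected reductive group.
\begin{enumerate}
\item If $M$ is any $B$-stable subspace of $\g$, then
\[
H^i(G/B,S^j(M^*))=0\qquad\text{for all $i>0$ and $j\ge0$.}
\]
\item If $I$ is an ideal, then $H^0(G/B,S^j(I^*))\simeq\C^j[\cov_I]$ for all $j\ge0$.
\item Two ideals $I$ and $J$ are $G/B$-equivalent if and only if $\orb_I=\orb_J$ and the subgroups $K_I$ and $K_J$ are conjugate in $A(e)$.
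\end{enumerate}
\end{thm}

For $GL(n)$ the groups $A(e)$ are trivial, so the cohomology depends only on $\orb_I$, as was found in \cite{AS} and \cite{FS}. We prepare for the proof with two standard lemmas. All varieties are quasi-projective.

\begin{lem}[Koll\'ar]\label{kollar}
Let $f:Y\to X$ be a projective surjective morphism of irreducible varieties, where $Y$ is smooth and $X$ is normal with rational singularities. Suppose that a general fiber is connected and that its structure sheaf has no higher cohomology. Then $Rf_*\cO_Y=\cO_X$.
\end{lem}

\begin{proof}
For smooth projective $X$, this is contained in \cite[Theorem 7.1]{Ko}. In general, choose resolutions $p:X'\to X$ and $q:Y'\to Y$ such that $f$ lifts to $f':Y'\to X'$, and extend $f'$ to a morphism of smooth projective varieties. Its general fiber is smooth and birational to that of $f$. Hence $Rf'_*\cO_{Y'}=\cO_{X'}$, and
\[
Rf_*\cO_Y=Rf_*Rq_*\cO_{Y'}=Rp_*\cO_{X'}=\cO_X.\qedhere
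\]
\end{proof}

\begin{lem}\label{split}
Let $f:W\to Y$ be projective and surjective, with $Y$ smooth and irreducible. For any line bundle $\cL$ on $Y$, the map $H^i(Y,\cL)\to H^i(W,f^*\cL)$ is injective.
\end{lem}

\begin{proof}
We may replace $W$ by a resolution of a closed subvariety that is generically finite over $Y$ and maps onto it. The Jacobian and the trace then give maps
\[
\cO_Y\to Rf_*\cO_W\to Rf_*\omega_{W/Y}\to\cO_Y,
\]
whose composite is multiplication by $\deg f$. Now tensor with $\cL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (2) is \eqref{H0}.

\medskip

\emph{Step 1: vanishing for $M\subset\bo$.}
For an ideal $I$, the general fiber of $Y_I\to X_I$ is isomorphic to a component of $F$. By Lemma~\ref{rational} and Proposition~\ref{fiber}, Lemma~\ref{kollar} applies to this map. Since $X_I$ is affine, $H^i(Y_I,\cO)=0$ for $i>0$.

If $M\subset\bo$ and $I=M\cap\nil$, then $B$ acts trivially on $M/I$. So $S^j(M^*)$ has a filtration whose quotients are sums of copies of the modules $S^r(I^*)$, and (1) holds for $M$.

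\medskip

\emph{Step 2: vanishing for general $M$.}
Let $\Theta$ be the set of simple roots $\alpha$ with $\g_{-\alpha}\subset M$. Let $P\supset B$ be the corresponding parabolic subgroup, write $\p=\lev\oplus\un$ for the Levi decomposition of its Lie algebra, and put $\lev'=[\lev,\lev]$. If $\beta>0$ and $\g_{-\beta}\subset M$, then every simple root occurring in $\beta$ lies in $\Theta$. Thus $M\subset\p$.

For $\alpha\in\Theta$, the space $M$ contains the coroot $\alpha^\vee$, and hence every positive root space on which $\alpha^\vee$ is nonzero. It follows that $M$ contains $\bo\cap\lev'$, as well as the lowest weight vector of each irreducible $\lev$-submodule of $\un$ on which $\lev'$ acts nontrivially. So $M\supset[\lev',\un]$. Therefore $M=H\oplus Q$, where $H=M\cap\lev'$ and $Q$ is the intersection of $M$ with the radical of $\p$. Moreover, $Q$ and $M'=\lev'\oplus Q$ are $P$-stable.

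Consider the map $G\times_BM\to G\times_PM'$. It is surjective, and its general fiber is the smooth projective variety
\[
\{gB\in P/B\mid g^{-1}\cdot y\in H\oplus\un\},
\]
for a regular semisimple element $y\in\lev'$, which we may take in the Lie algebra of $T$. This variety is $T$-stable. It contains all the $T$-fixed points $wB$ of $P/B$. For $\alpha\in\Theta$ it also contains the line joining $wB$ to $ws_\alpha B$, since $\g_{-\alpha}\subset H$. So it is connected, and it is rational by the Bia\l ynicki-Birula decomposition. Lemma~\ref{kollar} gives
\[
H^i(G\times_BM,\cO)=H^i(G\times_PM',\cO).
\]
The map $G\times_B(M\cap\bo)\to G\times_PM'$ is also surjective. By Lemma~\ref{split} and Step~1, the right-hand side is zero for $i>0$. This proves (1).

\medskip

\emph{Step 3: the equivalence classes.}
The ``if'' direction of (3) follows from (1) and (2). For the converse, we use two bases of the Grothendieck group $K_G(\cN)$ of equivariant coherent sheaves on the nilpotent cone \cite{Be} (see also \cite[\S1]{AS}).

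The first basis is indexed by dominant weights, and the global sections of its members are the linearly independent $G$-modules $\Ind_T^G\lambda$. So a class in $K_G(\cN)$ is determined by its virtual $G$-module of sections.

The second is indexed by the pairs $(\orb,\tau)$, where $\tau$ is an irreducible equivariant vector bundle on an orbit $\orb$. The basis element for $(\orb,\tau)$ is supported on $\overline{\orb}$ and restricts to $\pm\tau$ on $\orb$. When we expand $\mu_*\cO_{Y_I}$ in this basis, $\orb_I$ is the unique largest orbit that appears. Its coefficients are, up to sign, the multiplicities in $\Ind_{K_I}^{A(e)}\mathbf 1$.

Thus, if $I$ and $J$ are $G/B$-equivalent, then $\orb_I=\orb_J$ and
\[
\Ind_{K_I}^{A(e)}\mathbf 1\simeq\Ind_{K_J}^{A(e)}\mathbf 1.
\]
The groups $A(e)$, $K_I$, and $K_J$ are products over the simple factors of $\g$, so we may assume that $\g$ is simple. The last isomorphism says that $K_I$ and $K_J$ meet each conjugacy class of $A(e)$ in the same number of elements. If $A(e)$ is abelian, this forces $K_I=K_J$.

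In $S_3$, $S_4$, and $S_5$, nonconjugate subgroups of equal order occur only for the orders $2$ and $4$, and in $S_5$ also for $6$ and $12$. For order $4$, the cyclic subgroups are the ones containing a $4$-cycle. The remaining classes are separated by the number of transpositions they contain: $0$ or $1$ for order $2$; $0$ or $2$ for order $4$; $0$, $1$, or $3$ for order $6$; and $0$ or $4$ for order $12$. So $K_I$ and $K_J$ are conjugate.
\end{proof}

\begin{rmk}
Let $\mathcal P_I(\,\cdot\,;q)$ be the $q$-analogue of Kostant's partition function in which only the roots of $I$ are allowed, and let $\nu$ be dominant. By Theorem~\ref{main} and Bott's theorem (compare \cite{Pa2}), the sum over the Weyl group
\[
\sum_{w}(-1)^{\ell(w)}\,\mathcal P_I\bigl(w(\nu+\rho)-\rho;q\bigr)
\]
is the graded multiplicity of $V_\nu^*$ in $\C[\cov_I]$. In particular, its coefficients are nonnegative.
\end{rmk}

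\section{Twisting by a dominant weight}

We write line bundles additively when convenient. We will use the Kawamata--Viehweg theorem in the following form \cite[Theorem 1-2-5 and Remark 1-2-6]{KMM}. Suppose that $W$ is projective over an affine variety, that $(W,\Delta)$ is klt, and that $\cL$ is a line bundle with $\cL-K_W-\Delta$ relatively nef and big. Then $H^i(W,\cL)=0$ for $i>0$.

Our first statement holds in every type. It contains both the vanishing of section~3 for ideals and the theorems of Broer mentioned in the introduction.

\begin{prop}\label{induced}
Conjecture~\ref{conj} holds if $\langle\lambda,\alpha^\vee\rangle=0$ for each simple root $\alpha$ with $\g_\alpha\not\subset I$.
\end{prop}

\begin{proof}
Let $P\supset B$ be the parabolic subgroup whose Levi factor $L$ has these simple roots. Then $\lambda$ is a character of $P$, and $I=I_L\oplus\un$ for an ideal $I_L$ of $L$. Put
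\[
Y'=G\times_P(X_{I_L}\times_{\lev}\p).
\]
Locally on $G/P$, the map $Y_I\to Y'$ is the product of $Y_{I_L}\to X_{I_L}$ with a smooth variety. So $H^i(Y_I,\cL_\lambda)=H^i(Y',\cL_\lambda)$, by Step~1 above applied to $L$.

By Lemma~\ref{rational}, $Y'$ is klt. Its canonical sheaf is trivial, since the contributions of $\un$ and $\g/\p$ cancel. The orbit $\orb_I$ is induced from $\orb_{I_L}$, so it has dimension $\dim\orb_{I_L}+2\dim\un=\dim Y'$ \cite{LS}. Thus $Y'\to\overline{\orb}_I$ is generically finite, and the nef line bundle $\cL_\lambda$ is relatively big. The Kawamata--Viehweg theorem finishes the proof.
\end{proof}

For the rest of the paper, $G$ is $Sp(N)$ or $\mathit{Spin}(N)$, and $m=\lfloor N/2\rfloor\ge2$. We use Bourbaki's notation $\ve_i$, $\alpha_i$, $\varpi_i$. In type $D$, the two sets of indices
\[
\{i\mid\g_{\ve_i-\ve_m}\subset I\}\qquad\text{and}\qquad\{i\mid\g_{\ve_i+\ve_m}\subset I\}
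\]
are initial segments. We label the two spin nodes so that the first set is contained in the second.

\begin{thm}\label{classical}
Let $I$ be a nonzero ideal. We have
\[
H^i(G/B,S^j(I^*)\otimes\C_{-\lambda})=0\qquad\text{for all $i>0$ and $j\ge0$}
\]
in each of the following cases:
\begin{enumerate}
\item $G=Sp(2m)$ and $\lambda+\varpi_m-\varpi_d$ is dominant, where $d$ is the number of long roots in $I$;
\item $G=\mathit{Spin}(N)$ and $\lambda-2\varpi_m$ is dominant.
\end{enumerate}
\end{thm}

In type $A$, Kato \cite{Ka} compactifies $Y_I$ inside a space of lattices, extending a construction of Lusztig \cite{Lu}. The towers of lattices below are modeled on his, and on the description in \cite{Gr}. We work instead with a bundle of Hermitian forms over such a tower, and we recover $Y_I$ from a transverse slice. The comparison of canonical classes was suggested by the work of He and Thomsen \cite{HT} on symmetric subgroups. We set up the notation and prove three lemmas before turning to the theorem.

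Let $V=\C^N$ carry the form $\langle\ ,\ \rangle$, with $\langle w,v\rangle=\sigma\langle v,w\rangle$. Here $\sigma=1$ in the orthogonal case and $\sigma=-1$ in the symplectic case. Then $G/B$ is a component of the variety of complete flags with $F_{N-a}=F_a^\perp$. For $a\le m$, we have $\det F_{N-a}^*\simeq\det F_a^*=\cL_{\ve_1+\dots+\ve_a}$.

Take a standard basis $v_1,\dots,v_N$ adapted to the flag $F_\bullet$ fixed by $B$. The root coordinates on $\nil$ are the functions $\langle xv_a,v_b\rangle$ with $a+b>N+1$ and $a\le b$, where $a=b$ is excluded if $\sigma=1$. The set of coordinates that are nonzero on $I$ is closed under increasing $a$ or $b$; in type $D$, this uses our labeling. So $I$ is cut out of $\g$ by conditions of the form $\langle xF_a,F_b\rangle=0$.

Let $n$ be the largest integer with $\langle IF_n,F_n\rangle=0$, and put $d=N-n$. Then $1\le d\le m\le n$, and in the symplectic case $d$ is the number in the theorem. Let $h(i)$ be the least integer with $IF_i\subset F_{h(i)}$. The function $h$ is nondecreasing, $h(i)<i$, and $h(n)\le d$. Every condition defining $I$ has $\min(a,b)\le n$, so
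\begin{equation}\label{flags}
Y_I=\{(F_\bullet,x)\in G/B\times\g\mid xF_i\subset F_{h(i)}\text{ for }1\le i\le n\}.
\end{equation}

A \emph{chain} is an increasing sequence $\Lambda=(\Lambda_a)_{a\in\Z}$ of $\C[[t]]$-lattices in $V((t))$ with $\dim\Lambda_a/\Lambda_{a-1}=1$ and $t\Lambda_a=\Lambda_{a-N}$. The chains that agree with $\Lambda$ at all $a\not\equiv i\pmod N$ form a projective line, the \emph{$i$-line} through $\Lambda$. Put $L_0=V[[t]]$.

Let $(i_1,\dots,i_s)$ be the word obtained by concatenating the blocks
\[
(h(i)+N-1,\ h(i)+N-2,\ \dots,\ i)\qquad(i=1,\dots,n).
\]
In the orthogonal case only, we append a reduced word for the longest permutation in the letters $n+1,\dots,N+d-1$. Let $Z$ be the variety of sequences of chains $(\Lambda^0,\dots,\Lambda^s)$ in which $\Lambda^0_0=L_0$ and $\Lambda^j$ lies on the $i_j$-line through $\Lambda^{j-1}$. It is a tower of $\mathbb P^1$-bundles over the variety $Z_0$ of complete flags in $V$. The divisors $\partial_j=\{\Lambda^j=\Lambda^{j-1}\}$ have simple normal crossings, and we put $\partial=\sum\partial_j$.

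For $1\le i\le n$, let $L_i$ be the $i$-th member of the chain reached at the end of block $i$. This block does not move the members numbered $h(i),\dots,i-1$. By induction, the chain reached has $a$-th member $L_a$ for $h(i)\le a\le i$. Consequently,
\begin{equation}\label{tower}
L_{i-1}\subset L_i\subset t^{-1}L_{h(i)},\qquad\dim L_i/L_{i-1}=1,
\end{equation}
and $\Lambda^s_a=L_a$ for $d\le a\le n$.

Conversely, every sequence satisfying \eqref{tower} occurs. At the letter $a$ of block $i$, replace $\Lambda_a$ by $\Lambda_{a-1}+L_i$ if $L_i\not\subset\Lambda_{a-1}$, and leave it alone otherwise. The remaining members of $\Lambda^s$ form a complete flag
\[
E_a=\Lambda^s_{n+a}/L_n\qquad\text{in}\qquad E=t^{-1}L_d/L_n,\qquad\dim E=2d.
\]
In the orthogonal case, the appended word lets us reach every such flag.

Let $D^j_a$ be the globally generated line bundle $\det(\Lambda^j_a/t^kL_0)^{-1}$, where $k\gg0$. A line bundle on $Z$ is determined by its degrees on the following \emph{test curves}: the curves along which $\Lambda^0=\dots=\Lambda^{j-1}$ is fixed and $\Lambda^j=\dots=\Lambda^s$ runs over an $i_j$-line, and those along which $\Lambda^0=\dots=\Lambda^s$ runs over an $i$-line with $0<i<N$. When $\Lambda^j$ runs over an $i$-line, $D^j_a$ has degree $1$ if $a\equiv i\pmod N$, and degree $0$ otherwise. So $D^j_a$ depends only on $a$ modulo $N$. We put
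\[
R^j=\sum_{a=0}^{N-1}D^j_a,\qquad D_a=D_a^s,\qquad\theta_a=\det E_a^*=D_{n+a}-D_n.
\]

The first lemma is the usual formula for a Bott--Samelson variety.

\begin{lem}\label{canonical}
We have $-K_Z=\partial+R^0+R^s$. There are rational numbers $0<c_j<1$ such that $A=R^0+\sum c_j\partial_j$ is ample.
\end{lem}

\begin{proof}
On $Z_0$, the class $R^0$ is ample and $-K_{Z_0}=2R^0$. Write $i=i_j$. The relative anticanonical class of the $j$-th $\mathbb P^1$-bundle is $2D^j_i-D^j_{i-1}-D^j_{i+1}$. The divisor $\partial_j$ is the zero locus of the map $\Lambda^j_i/\Lambda^j_{i-1}\to\Lambda^j_{i+1}/\Lambda^{j-1}_i$, so its class is $D^j_i+D^{j-1}_i-D^j_{i-1}-D^j_{i+1}$. The difference of these two classes is $R^j-R^{j-1}$, and summing over $j$ gives the formula. Since $\partial_j$ is relatively ample for the $j$-th bundle, we may take $1\gg c_1\gg\dots\gg c_s>0$.
\end{proof}

Let $\cH$ be the space of $\beta\in\End(V)((t))$ with $\beta(-t)^*=-\beta(t)$, where $*$ denotes the adjoint. Each $\beta$ defines a bilinear form on $V((t))$,
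\[
(v,w)_\beta=\Res_{t=0}\langle\beta(t)v(t),w(-t)\rangle,
\]
which satisfies
\begin{equation}\label{symmetry}
(w,v)_\beta=\sigma(v,w)_\beta,\qquad(tv,w)_\beta=-(v,tw)_\beta.
\end{equation}
Every form that satisfies \eqref{symmetry} and vanishes on some lattice arises from a unique $\beta$. For the last chain $\Lambda=\Lambda^s$, consider the conditions
\[
(\mathrm C_a)\qquad(\Lambda_a,\Lambda_{N-a})_\beta=0.
\]
By \eqref{symmetry}, the condition $(\mathrm C_a)$ depends only on $\pm a$ modulo $N$. Let $U\subset\cH$ be defined by all of these conditions, and let $U^+\supset U$ be defined by those with $d\le a\le n$. Choose vectors $u_a$ with $\Lambda_a=\Lambda_{a-1}+\C u_a$ and $tu_a=u_{a-N}$. The numbers $(u_a,u_b)_\beta$, which vanish for $a+b\ll0$, serve as coordinates on $\cH$, subject only to \eqref{symmetry}. Both $U$ and $U^+$ are coordinate subspaces.

Since $L_0\subset L_d\subset L_n$, every $\beta\in U^+$ is a power series. For $k\gg0$, every $\beta\in\cH$ divisible by $t^k$ lies in $U$, at all points of $Z$. Let $\cH_k$ be the space of power series in $\cH$, taken modulo $t^k$. From now on, we regard $U\subset U^+$ as sub-bundles of $Z\times\cH_k$.

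For $\beta\in U^+$, the formula $q_\beta(v,w)=(v,tw)_\beta$ defines a form on $E$. It is symmetric if $\sigma=-1$ and alternating if $\sigma=1$. In the coordinates above, one sees that every such form on $E$ arises, and that $\beta\in U$ if and only if $q_\beta(E_a,E_{2d-a})=0$ for all $a$.

\begin{lem}\label{determinant}
We have $\det U^*=R^s+\sigma(D_m-D_0)$. In the symplectic case,
\[
\det(U^+)^*=R^s-D_m+D_n-\sum_{a=1}^{2d-1}\theta_a.
\]
\end{lem}

\begin{proof}
Along a test curve, $\Lambda^s$ runs over an $i$-line, where we may take $1\le i\le N$. Put $\ell_a=(\Lambda_a/\Lambda_{a-1})^*=D_a-D_{a-1}$. The conditions $(\mathrm C_a)$ with $a\not\equiv\pm i$ define a constant space $U'\supset U$, and $\deg U^*=\deg(U'/U)$.

Suppose first that $2i\not\equiv\pm1\pmod N$. Then $U$ is cut out of $U'$ by the single coordinate $(u_i,u_{N-i})_\beta$. So $U'/U=\ell_i+\ell_{N-i}$, unless \eqref{symmetry} forces this coordinate to vanish identically, in which case $U'=U$. The degree is therefore $1+\sigma$ if $2i=N$, it is $1-\sigma$ if $i=N$, and it is $1$ otherwise.

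In the remaining cases, $N=2m+1$, $\sigma=1$, and $i$ is $m$ or $m+1$. Now $U$ is cut out by $(u_m,u_m)_\beta$ and $(u_m,u_{m+1})_\beta$. Hence
\[
\det(U'/U)=3\ell_m+\ell_{m+1}=2D_m+D_{m+1}-3D_{m-1},
\]
which has degree $2$ for $i=m$ and degree $1$ for $i=m+1$. This proves the first formula.

If $\sigma=-1$, then $U^+/U$ has a filtration with quotients $\ell_{n+a}+\ell_{n+b}$, for $1\le a\le b$ and $a+b\le2d$. So $\det(U^+/U)=\theta_d+\sum_{a=1}^{2d-1}\theta_a$. As $\theta_d=D_0-D_n$, the second formula follows.
\end{proof}

Let $\cU$ be the total space of $U$ in the orthogonal case, and of $U^+$ in the symplectic case. Embed $\g$ in $\cH_k$ as an affine subspace by $x\mapsto t-x$, and let
\[
W=\cU\times_{\cH_k}\g\subset Z\times\g.
\]
For $k\gg0$, the group $\Gamma=GL_N(\C[t]/t^k)$ acts compatibly on $Z$, $\cH_k$, and $\cU$.

\begin{lem}\label{slice}
\begin{enumerate}
\item The variety $W$ is smooth, and $K_W=K_{\cU}|_W$. If $\Delta$ is a $\Gamma$-stable $\mathbb Q$-divisor such that $(\cU,\Delta)$ is klt, then $(W,\Delta|_W)$ is klt.
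\item After discarding some components of $W$ in type $D$, there is a projective surjective morphism $f:W\to Y_I$ with $D_a|_W=f^*\det F_a^*$ for $d\le a\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Up to sign, the element $yt^r$ of the Lie algebra of $\Gamma$ moves $\beta=t-x$ in the direction
\[
t^r\bigl(\beta y+(-1)^ry^*\beta\bigr).
\]
This polynomial has degree at most $r+1$. Its coefficient of $t^{r+1}$ is $y+(-1)^ry^*$, which takes every value allowed in $\cH$. The constant terms allowed in $\cH$ form $\g$. So the action map $\Gamma\times\g\to\cH_k$ is smooth. It follows that $\cU\to\cH_k$ is transverse to the affine subspace $\g$, and that $\Gamma\times W\to\cU$ is smooth. The assertions of (1) follow.

(2) At a point of $W$ we have $(L_n,L_0)_{t-x}=0$, which says that $(t-x)L_n\subset L_0$. So the polar part of any $v\in L_n$ is $\sum_{r\ge0}t^{-r-1}x^r\Res v$. Hence $\Res$ embeds $L_n/L_0$ in $V$ and carries the action of $t$ to that of $x$. Moreover,
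\begin{equation}\label{residue}
(v,w)_{t-x}=-\langle\Res v,\Res w\rangle\qquad(v,w\in L_n).
\end{equation}
Put $F_i=\Res L_i$ for $i\le n$. By \eqref{tower}, $xF_i\subset F_{h(i)}$. By \eqref{residue}, $F_{N-a}=F_a^\perp$ for $d\le a\le n$, and we use the same formula to define $F_{N-a}$ for $a<d$. In type $D$, we keep only the components of $W$ on which this flag lies in $G/B$. In view of \eqref{flags}, we obtain a morphism $f:W\to Y_I$ with the stated effect on line bundles. It is projective because $W$ is projective over $\g$.

Given $(F_\bullet,x)\in Y_I$, the element $x$ is nilpotent, so we may define
\[
L_i=L_0+\Bigl\{\sum_{r\ge0}t^{-r-1}x^rv\Bigm|v\in F_i\Bigr\}.
\]
These lattices satisfy \eqref{tower}, so they come from a point of $Z$. By \eqref{residue}, $t-x$ lies in $U^+$ at this point. In the orthogonal case, the alternating form $q_{t-x}$ admits a complete flag with $q_{t-x}(E_a,E_{2d-a})=0$ for all $a$. We may choose the point of $Z$ to have this flag, and then $t-x\in U$. Thus $f$ is surjective.
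\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
By Lemmas~\ref{split} and~\ref{slice}, it is enough to show that $H^i(W,f^*\cL_\lambda)=0$ for $i>0$. Put $\Delta_0=\sum(1-c_j)\partial_j$, so that $\partial+R^0=\Delta_0+A$. The class $A$ is ample on $W$ relative to $\g$.

\medskip

\emph{Step 1: the orthogonal case.}
Lemmas~\ref{canonical} and~\ref{determinant} give
\[
-K_{\cU}=-K_Z-\det U^*=\Delta_0+A+D_0-D_m.
\]
On $W$ we have $D_m=f^*\cL_{2\varpi_m}$, and so
\[
f^*\cL_\lambda-K_W-\Delta_0=A+D_0+f^*\cL_{\lambda-2\varpi_m}.
\]
The last two terms are globally generated, so the sum is relatively ample. The pair $(W,\Delta_0)$ is klt by Lemma~\ref{slice}, and the Kawamata--Viehweg theorem applies.

\medskip

\emph{Step 2: a divisor in the space of symmetric matrices.}
Let $\delta_a$ be the leading principal $a\times a$ minor of a symmetric $2d\times2d$ matrix $(q_{ab})$, and put $\delta=\delta_1\cdots\delta_{2d-1}$. We claim that the log canonical threshold of $\delta$ is at least $1/2$ at every point. We use the antidiagonal degeneration familiar from the study of matrix Schubert varieties.

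Give $q_{ab}$ the weight $(a-b)^2$. The unique term of greatest weight in $\delta_a$ is the product along the antidiagonal. Different minors have disjoint antidiagonals, so rescaling the variables degenerates $\delta$ to a monomial in which every exponent is at most $2$. This monomial has threshold at least $1/2$. By semicontinuity \cite[\S9.5.D]{La}, so does $\delta$ at the origin. Since $\delta$ is homogeneous, the claim follows.

\medskip

\emph{Step 3: the symplectic case.}
This time, Lemmas~\ref{canonical} and~\ref{determinant} give
\[
-K_{\cU}=\Delta_0+A+\sum_{a=1}^{2d-1}\theta_a+D_m-D_n.
\]
The determinant of $q_\beta|_{E_a}$ is a section of $2\theta_a$ on $\cU$, with $\Gamma$-stable divisor $\Delta_a$. For a small rational number $\eta>0$, put
\[
\Delta=\Delta_0+\frac{1-\eta}{2}\sum_{a=1}^{2d-1}\Delta_a.
\]
The map $U^+\to S^2E^*$ is surjective. So, locally on $Z$, the pair $(\cU,\Delta)$ is the product of $(Z,\Delta_0)$, an affine space, and the space of symmetric matrices with the divisor $\frac{1-\eta}{2}\operatorname{div}\delta$. It is klt by Step~2, and hence $(W,\Delta|_W)$ is klt.

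On $W$ we have $D_m=f^*\cL_{\varpi_m}$ and $D_n=f^*\cL_{\varpi_d}$. Therefore
\[
f^*\cL_\lambda-K_W-\Delta\ \sim_{\mathbb Q}\ \Bigl(A+\eta\sum_{a=1}^{2d-1}\theta_a\Bigr)+f^*\cL_{\lambda+\varpi_m-\varpi_d}.
\]
For small $\eta$ this class is relatively ample, and the Kawamata--Viehweg theorem applies again.
\end{proof}

\begin{rmk}
Let $P$ be a parabolic subgroup of $Sp(2m)$ whose Levi factor is a product of general linear groups. Its nilradical has $d=m$, so Theorem~\ref{classical} answers Broer's question for $P$ and every dominant weight.

For general $I$, our argument leaves Conjecture~\ref{conj} open in the symplectic groups when $d<m$ and $\langle\lambda,\alpha_d^\vee\rangle=0$, and in the orthogonal groups when $\langle\lambda,\alpha_m^\vee\rangle\le1$. The loss comes from the term $\sigma(D_m-D_0)$ in Lemma~\ref{determinant}. For those weights, and in the exceptional groups, we prove only the cases covered by Proposition~\ref{induced}.
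\end{rmk}

\end{document}
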